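\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\T{\mathbb T}
\def\w{\mathbb W}
\def\m{\mathcal M}
\def\H{\mathcal H}
\def\eps{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\numberwithin{equation}{section}

\begin{document}
\title[Typical periodic optimization]{Typical periodic optimization for dynamical systems: Smooth functions and toral automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the smooth Yuan--Hunt conjecture, and the prevalence form of the Hunt--Ott conjecture, for all irreducible hyperbolic toral automorphisms. In every dimension, and for every $2\le r\le\infty$, an open, dense and prevalent set of $C^r$ functions have a unique maximizing measure, carried by a periodic orbit.

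The proof rests on a structural theorem valid for every $C^2$ Axiom A diffeomorphism. The maximizing measure of a typical $C^r$ function is either periodic, or is carried by a linearly recurrent Cantor set containing two orbits that approach each other exceptionally fast. For irreducible automorphisms the second alternative is excluded by means of Schmidt's subspace theorem.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{intro}

Let $T$ be a diffeomorphism of a compact manifold $M$, and let $\m(T)$ be its set of invariant Borel probability measures. A measure in $\m(T)$ is \emph{maximizing} for a continuous function $f$ if it gives $f$ the largest possible integral. We say that $f$ has the \emph{periodic optimization} property if it has only one maximizing measure, and this measure is carried by a periodic orbit.

On numerical evidence, Hunt \& Ott \cite{HO96} conjectured that periodic optimization is typical, in a probabilistic sense, among smooth functions over chaotic systems. Yuan \& Hunt \cite{YH99} conjectured the topological counterpart for expanding maps and Axiom A diffeomorphisms. For Lipschitz functions the topological statement was proved by Contreras \cite{C16} in the expanding case. Huang, Lian, Ma, Xu \& Zhang \cite{HLMXZ} proved it for Axiom A systems, with Lipschitz or $C^1$ functions, and \cite{HHJL} allows the system to vary as well. Huang, Jenkinson, Xu \& Zhang \cite{HJXZ} extended the Lipschitz theory to sofic shifts and beyond, through a structural theorem locating the obstruction to periodicity. On the probabilistic side, following Bochi \& Zhang \cite{BZ16}, prevalence among Lipschitz functions on shifts of finite type was recently established by Hao, Koval \& Li \cite{HKL}.

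These results concern functions with at most one derivative. The basic perturbation, a small multiple of the distance to a long periodic orbit, has no substitute that is small in $C^r$ for large $r$. The smooth problem was solved by Gao, Shen \& Zhang \cite{GSZ} for real analytic, and for generic, expanding maps of the circle, by an argument whose last step is one-dimensional. We know of no published result for $r\ge2$ that applies to an Anosov diffeomorphism.

In this article we settle the smooth problem for the classical Anosov diffeomorphisms of tori, in all dimensions. An automorphism of $\T^d=\R^d/\Z^d$ is \emph{irreducible} if its characteristic polynomial is irreducible over $\Q$.

\begin{thm}\label{main}
Let $T$ be an irreducible hyperbolic automorphism of $\T^d$, and let $2\le r\le\infty$. The functions with the periodic optimization property contain an open, dense and prevalent subset of $C^r(\T^d)$.
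\end{thm}

There is no assumption on the relative sizes of the eigenvalues, and the system is not perturbed.

Most of the proof applies to arbitrary diffeomorphisms. An infinite subshift is \emph{linearly recurrent} if, for some $L$ and all $n$, each of its words of length $Ln$ contains each of its words of length $n$. Such a subshift is minimal and uniquely ergodic, and has at most $Ln$ words of length $n$. If $K$ is a hyperbolic set conjugate to one, let $\chi^+$ be its smallest positive Lyapunov exponent and $-\chi^-$ its largest negative one. A \emph{strong connection} in $K$ is a pair of distinct points $x,y\in K$ such that
\begin{equation}\label{strong}
\limsup_{n\to\infty}\tfrac1n\log d(T^{n}x,T^{n}y)<-\chi^-
\quad\text{or}\quad
\limsup_{n\to\infty}\tfrac1n\log d(T^{-n}x,T^{-n}y)<-\chi^+ .
\end{equation}

\begin{thm}\label{structure}
Let $T$ be a $C^2$ diffeomorphism and let $2\le r<\infty$. A prevalent $f\in C^r(M)$ has a unique maximizing measure $\mu$. If $K=\supp\mu$ is a hyperbolic set, as it always is when $T$ is Axiom A, then one of the following holds.
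\begin{itemize}
\item[(a)] $K$ is a periodic orbit, and $\mu$ is the unique maximizing measure of every function $C^1$-close to $f$.
\item[(b)] $K$ is conjugate to a linearly recurrent subshift whose cylinders all have rational measure, and $K$ contains a strong connection.
\end{itemize}
\end{thm}

In particular, over every $C^2$ Axiom A diffeomorphism the typical optimum has at most linear complexity. This is a quantitative form of the low complexity predicted by Bochi \cite{Boc18}.

For a toral automorphism, a strong connection forces a power series with very structured coefficients to vanish at an eigenvalue. Say that a sequence $(d_j)_{j\ge0}$ has \emph{bounded block rank} if there is $s$ such that, for infinitely many $q$, the blocks $(d_{iq},\dots,d_{iq+q-1})$, $i\ge0$, take at most $s$ values. The following shows that the vanishing spreads to conjugate eigenvalues.

\begin{thm}\label{arith}
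Let $\lambda$ be a unit of a number field $F$, and let $(d_j)$ be a sequence in $F$ of bounded block rank. If $\sum_j\tau(d_j\lambda^j)=0$ for one embedding $\tau:F\to\C$ with $|\tau\lambda|<1$, then the same is true for every such embedding.
\end{thm}

We do not prove the smooth conjecture for all Axiom A diffeomorphisms. We know of no system for which (b) occurs typically, but we cannot exclude it in general, even for the product of two automorphisms of $\T^2$ with eigenvalues of different moduli.

Several ingredients come from earlier work. Prevalent uniqueness of the maximizing measure is due to Morris \cite{Mo21}. Short periodic approximations come from Bressaud \& Quas \cite{BQ07}, and cutting an orbit at a close return is the device of \cite{C16,HLMXZ}. The idea that competing orbits must have matching word frequencies, and that this limits their length, appears in \cite{HKL}. Transversality was used to restrict the branching of the maximizing set in \cite{GSZ}, and our version follows Hunt \& Kaloshin \cite{HK99}. Computing cylinder measures from acyclic extension graphs is borrowed from the theory of dendric shifts (see \cite{BCDLPP}). Theorem \ref{arith} uses a method of Corvaja \& Zannier \cite{CZ02}, and is related to \cite{AB07,AF17} (see Remark \ref{transc}).

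The article is organised as follows. Section \ref{prelim} fixes notation and codes hyperbolic minimal sets. Section \ref{typical} establishes three almost sure properties of a smooth function. In Section \ref{rigidity} we show that a non-periodic optimum has rigid word frequencies, and that this forces linear recurrence. The structural theorem is proved in Section \ref{structural}, Theorem \ref{arith} in Section \ref{series}, and Theorem \ref{main} in Section \ref{toral}.

\section{Preliminaries}\label{prelim}

Throughout, $T$ is a $C^2$ diffeomorphism of a smooth closed manifold $M\subset\R^N$. We extend $T$, and functions on $M$, to $\R^N$ using the nearest-point projection onto $M$ and a cut-off far from $M$. Then $DT$ annihilates normal vectors, and over a hyperbolic set we count these as part of the stable bundle $E^s$. We write $\nu(f)=\int f\,d\nu$ and $\beta(f)=\max_{\nu\in\m(T)}\nu(f)$. The letters $C>0$ and $\theta\in(0,1)$ denote constants which may change from line to line. Standard hyperbolic theory is used as in \cite{KH95}.

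\begin{defn}
A function $f\in C^1(M)$ is \emph{locked} if some periodic measure is the unique maximizing measure of every function $C^1$-close to $f$. The locked functions form a $C^1$-open set $P$.

A subset of $C^r(M)$ is \emph{prevalent} \cite{HSY92} if it contains a Borel set all of whose translates have full measure for one compactly supported probability measure. Prevalent sets are dense.
\end{defn}

\begin{notation}
Subshifts are two-sided, over finite alphabets, with shift map $\sigma$. For a subshift $K$, let $\w_n(K)$ be its set of words of length $n$, and $p(n)=|\w_n(K)|$. Let $K_n$ be the shift of finite type consisting of the sequences whose words of length $n$ all lie in $\w_n(K)$. The measure of the cylinder defined by a word $w$ is written $\mu[w]$. Let $Y_L$ be the smallest subshift containing all linearly recurrent subshifts with constant $L$ on a given alphabet.
\end{notation}

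\begin{lem}\label{LR}
\begin{itemize}
\item[(a)] In a point of a linearly recurrent subshift with constant $L$, distinct occurrences of a word of length $n$ are more than $n/2L$ apart.
\item[(b)] $Y_L$ has zero topological entropy.
\end{itemize}
\end{lem}
\begin{proof}
(a) Occurrences at distance $q\le n$ produce a word of length $n+q$ and period $q$. It has at most $q$ subwords of length $q+1$, whereas $p(q+1)>q$ because the subshift is infinite. So $n+q<L(q+1)\le2Lq$.

(b) Fix $n$. A word of $Y_L$ of length $jn$ is a concatenation of $j$ words drawn from some set of at most $Ln$ words of length $n$. The number of such sets does not depend on $j$. So the entropy is at most $n^{-1}\log(Ln)$, for every $n$.
\end{proof}

\begin{defn}
A \emph{horseshoe} consists of a transitive shift of finite type $\Sigma$ and disjoint compact sets $B_a\subset M$, one for each symbol. We require that each $x\in\Sigma$ determine exactly one point $\pi x$ with $T^n\pi x\in B_{x_n}$ for all $n\in\Z$, and that $\pi\Sigma$ be hyperbolic. Each $B_a$ is a finite union of closed balls from a fixed countable basis, so there are only countably many horseshoes.
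\end{defn}

The map $\pi$ is a conjugacy onto its image, and we use it to identify subsets of $\Sigma$, and measures on them, with their images. Sequences with a common future, or past, lie on a common stable, or unstable, manifold. So for $n\ge0$,
\begin{equation}\label{holder}
|\pi x-\pi y|\le C\theta^n\quad\text{if $x,y$ agree on $(-\infty,n]$ or on $[-n,\infty)$.}
\end{equation}
Here $\theta$ may be any number exceeding the contraction rates of $DT|E^s$ and $DT^{-1}|E^u$ over $\pi\Sigma$. In particular $\pi$ is H\"older. Conversely, since $T^{\pm1}$ are Lipschitz and the $B_a$ are disjoint,
\begin{equation}\label{gap}
|\pi x-\pi y|\ge e^{-C(n+1)}\quad\text{if $x,y$ differ somewhere in $[-n,n]$.}
\end{equation}

\begin{lem}\label{coding}
Suppose $f\in C^1(M)$ has a unique maximizing measure $\mu$, whose support $K$ is infinite and hyperbolic. Then $K$ is minimal, uniquely ergodic, and contained in a horseshoe $\Sigma$. Moreover there is a H\"older function $u$ on $\Sigma$ such that
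\begin{equation}\label{mane}
\tilde f:=f\circ\pi-\beta(f)+u-u\circ\sigma\le0\ \text{ on }\Sigma,\qquad \tilde f=0\ \text{ on }K.
\end{equation}
\end{lem}
\begin{proof}
We use \cite[Thm.~7.3]{HJXZ}, which states the following for Lipschitz $f$. Suppose a closed invariant set carries a maximizing measure, and no proper closed invariant subset does. Suppose also that returns to some non-empty relatively open subset are shadowed by periodic orbits with uniformly bounded total error. Then the set is minimal, and all its invariant measures are maximizing. By Anosov's closing lemma this applies to $K$, so $K$ is minimal and uniquely ergodic.

A minimal expansive system is totally disconnected \cite{Ma79}. So $K$ is covered by the interiors of disjoint sets $B_a$, small enough that the orbits staying in their union form a hyperbolic set and are determined by their itineraries. This codes $K$ as a subshift. By shadowing, $\Sigma=K_n$ is a horseshoe for large $n$.

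The inequality in \eqref{mane} is the Ma\~n\'e lemma \cite{B01,LT03}. Equality on $K$ follows from $\mu(\tilde f)=0$.
\end{proof}

\section{Typical smooth functions}\label{typical}

Fix $2\le r<\infty$. Let $\H$ be a Sobolev space on $M$, with an orthonormal basis $(e_i)$ of Laplace eigenfunctions. Take its order so large that $\sum_i\|e_i\|_{C^r}<\infty$. With independent standard normal variables $\xi_i$, the series $G=\sum_i\xi_ie_i$ converges almost surely in $C^r(M)$. We use two properties of $G$.
\begin{itemize}
\item[(G1)] If $0\ne\varphi\in\H$, then $G=t\varphi+G'$, where $t$ is normal with standard deviation $1/\|\varphi\|_\H$ and is independent of $G'$.
\item[(G2)] If $\Xi$ is a continuous linear functional on $C^1(M)$, then $\Xi(G)$ is normal with standard deviation $\|\Xi\|_*:=\sup\{\Xi(\varphi):\|\varphi\|_\H\le1\}$.
\end{itemize}
A property holds for \emph{almost every $f$} if, for each $f_0\in C^2(M)$, it holds almost surely for $f=f_0+G$. The conditions obtained in this section are Borel. Restricting the law of $G$ to a compact set of positive measure shows that they are prevalent in $C^r(M)$.

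Consider a horseshoe $\Sigma$, and a cylinder $U$ depending on coordinates in $[-n,n]$, $n\ge1$. By \eqref{gap} there is a smooth $\psi_U:M\to[0,1]$ with $\psi_U\circ\pi=1_U$ and
\begin{equation}\label{cutoff}
\|\psi_U\|_\H,\ \|\psi_U\,\ell\|_\H\le e^{c_1n}\quad\text{for every unit linear form $\ell$ on $\R^N$}.
\end{equation}
The constant $c_1$ depends only on $\H$ and the horseshoe.

\begin{lem}\label{growth} (Quadratic growth)

\noindent Almost every $f$ has a unique maximizing measure $\mu$. For each horseshoe $\Sigma$ carrying $\mu$, there is $C$ such that
\begin{equation}\label{quad}
|\nu[w]-\mu[w]|^2\le e^{C|w|}\big(\beta(f)-\nu(f)\big)
\end{equation}
for all non-empty words $w$ and all invariant measures $\nu$ on $\Sigma$.
\end{lem}
\begin{proof}
Let $\varphi$ be smooth with $|\varphi|\le1$. For any $h$, the function $b(t)=\beta(h+t\varphi)$ is convex and $1$-Lipschitz, so $b''$ is a measure of mass at most $2$. By the Hardy--Littlewood inequality, its maximal function is at most $\kappa$ outside a set of length $C/\kappa$. So by (G1), with probability at least $1-C\|\varphi\|_\H/\kappa$, there is a number $a$ with
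$$\beta(f+t\varphi)\le\beta(f)+at+\kappa t^2\quad\text{for all }t\in\R.$$
Every $\nu\in\m(T)$ then satisfies $t(\nu(\varphi)-a)\le\beta(f)-\nu(f)+\kappa t^2$. Optimizing in $t$ gives
$$|\nu(\varphi)-a|^2\le4\kappa\big(\beta(f)-\nu(f)\big).$$
In particular all maximizing measures give $\varphi$ the integral $a$. Letting $\kappa\to\infty$, for each $\varphi$ in a countable dense family, proves uniqueness.

Now take $\varphi=\psi_{[w]}$ and $\kappa=je^{c|w|}$. By \eqref{cutoff}, for large $c$ the failure probabilities sum over $w$ to $O(1/j)$. Letting $j\to\infty$ proves \eqref{quad}.
\end{proof}

\begin{lem}\label{locking}
For almost every $f$, if a hyperbolic periodic orbit carries a maximizing measure, then $f$ is locked.
\end{lem}
\begin{proof}
There are countably many hyperbolic periodic orbits. Fix one, $O$, with measure $\mu$. Let $\psi\ge0$ be smooth and vanish exactly on $O$. For any $h$, the set of $t$ such that $\mu$ maximizes $h+t\psi$ is stable under decreasing $t$. By (G1), almost surely, if $\mu$ maximizes $f$ then it maximizes $f+t\psi$ for some $t>0$. In that case $\beta(f)-\nu(f)\ge t\,\nu(\psi)$ for all $\nu\in\m(T)$.

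A point whose orbit stays near $O$ at all times in $[-n,n]$ is within $C\theta^n$ of $O$. Hence $\dist(x,O)\le C\sum_n\theta^{|n|}\psi(T^nx)$, and so $\nu(\dist(\cdot,O))\le C\nu(\psi)$. Averaging $\varphi\in C^1(M)$ over one period of $O$ gives
$$|\nu(\varphi)-\mu(\varphi)|\le C\|\varphi\|_{C^1}\,\nu(\dist(\cdot,O))\le C\|\varphi\|_{C^1}\,\nu(\psi).$$
So $\mu$ is the unique maximizing measure of $f+\varphi$ when $\|\varphi\|_{C^1}$ is small.
\end{proof}

The third property concerns the cost of exchanging futures between orbits.

\begin{defn}
Let $\Sigma$ be a horseshoe with memory $n_0$. If $x,y\in\Sigma$ agree on $[0,n_0]$, let $[x,y]\in\Sigma$ agree with $x$ on $(-\infty,0]$ and with $y$ on $[0,\infty)$. Given $x^1,\dots,x^m\in\Sigma$ agreeing on $[0,n_0]$, with indices modulo $m$, their \emph{exchange functional} is
$$\Xi(\varphi)=\sum_{j\in\Z}\Xi_j(\varphi),\qquad
\Xi_j(\varphi)=\sum_{i=1}^m\Big(\varphi(\pi\sigma^jx^i)-\varphi(\pi\sigma^j[x^i,x^{i+1}])\Big).$$
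\end{defn}

Pair the terms by their pasts when $j<0$, and by their futures when $j\ge0$. Then \eqref{holder} gives $|\Xi_j(\varphi)|\le C\theta^{|j|}\|\varphi\|_{C^1}$. In the same way $\Xi$ is defined on H\"older functions on $\Sigma$, and it vanishes on constants and coboundaries. So in the setting of Lemma \ref{coding},
\begin{equation}\label{positive}
\Xi(f)=\Xi(\tilde f)\ge0\quad\text{whenever }x^1,\dots,x^m\in K.
\end{equation}

\begin{lem}\label{transv} (Transversality)

\noindent For almost every $f$ the following holds, for each horseshoe $\Sigma$, all $L,m$, and all $\eps\in(0,\frac12)$. If $\delta>0$ is small enough, and $\Xi$ is the exchange functional of $m$ points of $\Sigma\cap Y_L$, then
$$\|\Xi\|_*\ge\delta\quad\Longrightarrow\quad|\Xi(f)|\ge\delta^{1+\eps}.$$
\end{lem}
\begin{proof}
It is enough to fix $\Sigma,L,m$ and a rational $\eps$. Tuples agreeing on $[-2n,2n]$ have functionals within $Cn\theta^n$ of each other in $C^1(M)^*$. By Lemma \ref{LR}(b), the functionals in question are therefore covered by $e^{o(l)}$ balls of radius $e^{-2l}$ in $C^1(M)^*$.

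Let $\Xi'$ be the centre of such a ball, with $\|\Xi'\|_*\ge e^{-l}/2$. By (G2), the probability that $|\Xi'(f)|\le e^{-(1+\eps/2)l}$ is $O(e^{-\eps l/2})$. By Borel--Cantelli, almost surely this happens for no such centre once $l$ is large. If $e^{-l}\le\delta<e^{1-l}$ and $\|\Xi\|_*\ge\delta$, comparison with the nearest centre gives $|\Xi(f)|\ge e^{-(1+\eps/2)l}-Ce^{-2l}\ge\delta^{1+\eps}$.
\end{proof}

\section{Frequency rigidity and linear recurrence}\label{rigidity}

\begin{notation}
Let $K$ be an infinite minimal subshift. Its \emph{Rauzy graph} $\Gamma_n$ has vertex set $\w_n(K)$, and each word of $\w_{n+1}(K)$ is an edge from its prefix to its suffix. This graph is strongly connected. Since $p(n+1)>p(n)$, some vertex has two outgoing edges. Let $g(n)\le p(n)$ be the length of the shortest closed path in $\Gamma_n$. Each closed path spells a periodic sequence in $K_{n+1}$.
\end{notation}

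\begin{defn}
An infinite minimal subshift $K$, with unique invariant measure $\mu$, is \emph{frequency-rigid} if there is an integer $R\ge2$ with the following property. For every $m\ge1$, each $w\in\w_{m+1}(K)$ has frequency exactly $\mu[w]$ in the sequence spelled by any closed path of $\Gamma_{Rm}$.
\end{defn}

In particular every $\mu[w]$ is then rational. The next lemma is a form of the result of \cite{BQ07}.

\begin{lem}\label{BQ}
For every infinite minimal subshift, $g(n)=e^{o(n)}$.
\end{lem}
\begin{proof}
Let $h$ be the topological entropy, and suppose $g(n)>2nq$. Cut each word of length $nq$ into $q$ blocks of length $n$. These blocks are distinct. Their set determines the word, since two blocks occurring in both orders would give a closed path shorter than $2nq$. So
$$e^{hnq}\le p(nq)\le\binom{p(n)}q\le\big(e\,p(n)/q\big)^q,$$
that is, $q\le e\,p(n)e^{-hn}$. Hence $g(n)\le2n(1+e\,p(n)e^{-hn})=e^{o(n)}$.
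\end{proof}

\begin{prop}\label{isrigid}
For almost every $f$, if $K=\supp\mu$ is infinite and hyperbolic, then the subshift $K$ of Lemma \ref{coding} is frequency-rigid.
\end{prop}
\begin{proof}
For large $n$, a closed path in $\Gamma_n$ defines a periodic measure $\nu$ on $\Sigma$. Each point of its support agrees with a point of $K$ on a central interval of length $n$. So \eqref{mane} gives $\beta(f)-\nu(f)\le C\theta^n$. By \eqref{quad} there is $R_0$ such that, for large $m$ and every closed path in $\Gamma_{R_0m}$,
\begin{equation}\label{close}
\sum_{|w|=m+1}|\nu[w]-\mu[w]|\le e^{-m}.
\end{equation}

Apply this to a shortest closed path. By Lemma \ref{BQ}, $\mu$ gives mass at least $1-e^{-m}$ to a set of $e^{o(m)}$ words of length $m+1$. So $\mu$ has zero entropy. Since $K$ is uniquely ergodic, the variational principle gives $p(n)=e^{o(n)}$.

Simple closed paths in $\Gamma_{R_0m}$ have length at most $p(R_0m)$. So the frequencies of $w$ along two of them are either equal, or differ by at least $p(R_0m)^{-2}>2e^{-m}$. By \eqref{close} they are equal. Every closed path decomposes into simple ones, and so does the circulation that $\mu$ defines on the edges of $\Gamma_{R_0m}$. Thus all closed paths give $w$ the frequency $\mu[w]$. Replacing $R_0$ by a large multiple covers the remaining values of $m$.
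\end{proof}

Rigidity makes the graphs $\Gamma_n$ branch often, but it also forbids two short paths from having the same endpoints. These two facts are compatible only at linear complexity.

\begin{thm}\label{rigidLR}
Let $K$ be frequency-rigid.
\begin{itemize}
\item[(a)] $K$ is linearly recurrent.
\item[(b)] There are $s$ and infinitely many $q$ such that, for each $x\in K$, the words $x_{[(i-1)q,(i+2)q)}$, $i\in\Z$, take at most $s$ values.
\end{itemize}
\end{thm}
\begin{proof}
(a) Keeping the last $m$ letters of each vertex projects paths in $\Gamma_{Rm}$ to paths in $\Gamma_m$. By rigidity, the projection of a closed path uses every edge. It therefore visits some vertex twice, and so
\begin{equation}\label{double}
g(Rm)\ge p(m),\qquad g(Rm)\ge2g(m).
\end{equation}

Let $H(n)$ be the entropy, under $\mu$, of the partition into cylinders of length $n$. Occurrences of a word of length $n$ are at least $g(n)$ apart, so $\log g(n)\le H(n)\le\log p(n)$. With \eqref{double} this gives $H(R^2n)\ge H(n)+\log2$. The increments of $H$ are non-increasing, so $H(n+1)-H(n)\ge(\log2)/(R^2n)$. This increment is the entropy of the Markov measure on $\Gamma_n$ with edge weights $\mu[w]$. Hence the spectral radius $\rho_n$ of $\Gamma_n$ satisfies
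\begin{equation}\label{radius}
\rho_n\ge2^{1/(R^2n)}.
\end{equation}

We claim that at most one path of length less than $g(m)$ joins two given vertices of $\Gamma_{Rm}$. Let $\alpha,\alpha'$ be two such paths, with $|\alpha|\ge|\alpha'|$. Let $n_w(\alpha)$ count how often the projection of $\alpha$ uses the edge $w$. Closing both paths by a common return path, rigidity gives
$$n_w(\alpha)-n_w(\alpha')=(|\alpha|-|\alpha'|)\,\mu[w]\quad\text{for all }w\in\w_{m+1}(K).$$
The projection of $\alpha$ repeats no vertex, so it omits some edge. Since all $\mu[w]$ are positive, $|\alpha|=|\alpha'|$. The two projections are now simple paths with the same start and the same edges, so they coincide. Hence $\alpha=\alpha'$.

By the claim, the sum of the powers $0,\dots,g(m)-1$ of the adjacency matrix of $\Gamma_{Rm}$ has all entries at most $1$. Therefore
$$\sum_{j<g(m)}\rho_{Rm}^{\,j}\le p(Rm)\le g(R^2m).$$
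Put $a(m)=g(m)/m$. Keeping the terms with $j\ge(g(m)-1)/2$ and using \eqref{radius}, we get
$$a(R^2m)\ge\frac{a(m)}{4R^2}\,2^{a(m)/(2R^3)}.$$
So there is $a_0>1$ such that $a(m)\ge a_0$ implies $a(R^2m)\ge a(m)^{2R^2}$. If this ever occurred, then $\log g(R^{2j}m)\ge(2R^2)^j\log a_0$ for all $j$. That is impossible, since $\log g(n)=O(n)$. Thus $g(m)<a_0m$ for all $m$.

In particular $p(Rm)\le a_0R^2m$. A word of length $Rm+p(Rm)$ traces a path in $\Gamma_{Rm}$ that contains a closed path. So it contains every word of length $m$, which proves (a).

(b) Let $L$ be a recurrence constant, and let $q$ be the greatest common divisor of the lengths of closed paths in $\Gamma_{Rm}$. Then $q\mu[w]$ is a positive integer for each $w\in\w_{m+1}(K)$, so $q\ge p(m+1)>m$. Any two occurrences in $x$ of a word of length $l=(R+4)q$ are a multiple of $q$ apart.

For $0\le j<q$, consider the words of length $l$ that occur in $x$ at the positions $(i-1)q-j$, $i\in\Z$. These $q$ sets of words are disjoint. Each is at least as large as the set of words $x_{[(i-1)q,(i+2)q)}$. The latter therefore has at most $p(l)/q\le L(R+4)$ elements.
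\end{proof}

\section{Strong connections and the structural theorem}\label{structural}

In this section $K$ is a linearly recurrent subshift, with constant $L$, in a horseshoe $\Sigma$. We assume that
\begin{equation}\label{side}
\chi:=\chi^+\le\chi^-,
\end{equation}
which can be arranged by replacing $T$ with $T^{-1}$. The first lemma adapts an idea of Lenz \cite{Le02}.

\begin{lem}\label{dominated}
Over $K$ there is a dominated splitting $E^u=E^w\oplus E^{uu}$, where $E^{uu}$ may be zero. Vectors in $E^w$ grow at the rate $\chi$, uniformly. Vectors in $E^{uu}$ grow uniformly at a strictly greater rate.
\end{lem}
\begin{proof}
Let $D^n$ be an exterior power of $DT^n$, with top exponent $\gamma$. By unique ergodicity, $\|D^n\|\le C_\eps e^{(\gamma+\eps)n}$ on $K$ for each $\eps>0$ (see \cite{Fu97}). We claim that $\frac1n\log\|D^n\|\to\gamma$ uniformly.

If not, there are $\delta>0$, arbitrarily large $n$, and $x\in K$ with $\|D^n(x)\|\le e^{(\gamma-\delta)n}$. The cocycle is H\"older. So there is $B$, independent of $n$, such that $\|D^n(y)\|\le2e^{(\gamma-\delta)n}$ whenever $y$ agrees with $x$ on $[-Bn,Bn]$. By linear recurrence, every orbit segment of length $3BLn$ contains such a slow segment of length $n$. Submultiplicativity then gives $\gamma\le\gamma+\eps-\delta/(3BL)+O(1/n)$. This is false for small $\eps$ and large $n$.

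So all singular values of $DT^n$ grow at uniform exponential rates. By \cite{BG09}, a uniform exponential gap between two consecutive singular values gives a dominated splitting of that index. This yields $E^w\oplus E^{uu}$. The uniform rates follow by applying the upper bound above to the restricted cocycles and their inverses.
\end{proof}

\begin{lem}\label{rates}
Suppose $K$ contains no strong connection, and let $\eps\in(0,\chi)$. There are $n_1$ and $C$ such that $K_{n_1}\subset\Sigma$, and the following hold for $x,y\in K_{n_1}$ and $n\ge0$.
\begin{itemize}
\item[(a)] If $x,y$ agree on $(-\infty,n]$ or on $[-n,\infty)$, then $|\pi x-\pi y|\le Ce^{-(\chi-\eps)n}$.
\item[(b)] If $x,y$ agree on $(-\infty,n]$ and $x_{n+1}\ne y_{n+1}$, then $|\pi x-\pi y|\ge C^{-1}e^{-(\chi+\eps)n}$.
\end{itemize}
\end{lem}
\begin{proof}
We may take $\eps$ small. The splitting and the uniform rates extend from $K$ to $K_n$ for large $n$, with arbitrarily small loss. So (a) follows from \eqref{holder} and \eqref{side}.

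For (b), choose an adapted norm in which $|DT^{-1}v|\ge e^{-\chi-\eps/2}|v|$ on $E^w$ and $|DT^{-1}v|\le e^{-\chi-2\eps}|v|$ on $E^{uu}$. Consider pairs that agree on $(-\infty,0]$ and differ at $1$, and put $d_n=\pi\sigma^{-n}y-\pi\sigma^{-n}x$. Then $d_n\to0$ uniformly, its stable component is $o(|d_n|)$, and its unstable component satisfies $d^u_{n+1}=DT^{-1}d^u_n+o(|d_n|)$.

So there is $n_2$ with the following two properties. First, if $|d_n^w|>|d_n^{uu}|$ for some $n\ge n_2$, then this inequality persists, and $|d^w_{j+1}|\ge e^{-\chi-\eps}|d^w_j|$ for all $j\ge n$. Second, if the inequality never holds for $n\ge n_2$, then $|d_n|=O(e^{-(\chi+\eps)n})$.

For a pair in $K$, the second case would be a strong connection. The inequality at a given time is an open condition on the pair, and the pairs in $K$ form a compact set. So for large $n_1$, every pair in $K_{n_1}$ satisfies it at some uniformly bounded time $n\ge n_2$. Together with \eqref{gap}, this proves (b).
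\end{proof}

\begin{lem}\label{area}
In the setting of Lemma \ref{rates}, suppose $x,y\in K_{n_1}$ agree on $[0,k]$, where $k\ge n_1$. Their exchange functional satisfies
$$|\Xi_j(\varphi)|\le C\|\varphi\|_{C^2}e^{-(\chi-\eps)k}\quad(0\le j\le k),\qquad
|\Xi(\varphi)|\le Ck\|\varphi\|_{C^2}e^{-(\chi-\eps)k}.$$
\end{lem}
\begin{proof}
Put $a=\chi-\eps$. At time $j\in[0,k]$ the orbits of $x,[x,y],y,[y,x]$ form a quadrilateral. By Lemma \ref{rates}(a), its two stable sides are $O(e^{-aj})$ and its two unstable sides are $O(e^{-a(k-j)})$. Let $\zeta_j\in\R^N$ be the alternating sum of the four corners. It is the difference of the two stable sides, and also the difference of the two unstable sides.

Write the increments of $\varphi$, and of $T$, along the two unstable sides as integrals of the derivative, and subtract. This gives
$$|\Xi_j(\varphi)|\le C\|\varphi\|_{C^2}(|\zeta_j|+e^{-ak}),\qquad \zeta_{j+1}=DT(\pi\sigma^jx)\,\zeta_j+O(e^{-ak}).$$
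Both $\zeta_0$ and $\zeta_k$ are $O(e^{-ak})$. Solve the recursion forwards from time $0$ in $E^s$, and backwards from time $k$ in $E^u$. We obtain $\zeta_j=O(e^{-ak})$, which proves the first bound. The terms with $j<0$ or $j>k$ sum to $O(\|\varphi\|_{C^1}e^{-ak})$ by Lemma \ref{rates}(a).
\end{proof}

The next result is where smoothness of the perturbations is overcome. A cycle in an extension graph gives an exchange that costs $f$ very little, yet is detected by a cut-off linear function.

\begin{prop}\label{forest}
Let $f\in C^2(M)$ satisfy the conclusion of Lemma \ref{transv}. Suppose it has a unique maximizing measure $\mu$, whose support $K$ is linearly recurrent and contains no strong connection. Then for every sufficiently long word $W$ of $K$, the number $\mu[W]$ is an integer combination of measures of shorter words.
\end{prop}
\begin{proof}
\emph{Constants.} With $c_1$ as in \eqref{cutoff}, fix an integer $J\ge20L+3$ such that $\chi J\ge4c_1(20L+3)$. Put
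$$B=24L^2+1,\qquad \eps_0=\frac1{16J^{B^2+1}},\qquad\eps=\frac{\chi\eps_0}{10(1+\chi)}.$$
Apply Lemmas \ref{rates} and \ref{area} with this $\eps$. Place $W$ on $[0,n-1]$, with $n$ large.

\emph{Choice of scale.} Consider the words of $K$ on $[-n,2n]$ that agree with $W$ on the central interval $I=[n/4,3n/4]$. They all occur in a single word of length $4Ln$. So by Lemma \ref{LR}(a) there are at most $B$ of them. For each pair of them, mark the disagreement nearest to $I$ on each side, if there is one. At most $B^2$ places are marked.

Let $D_0=\lfloor n/(8J^{B^2+1})\rfloor$. For one of the values $D=J^iD_0$, $0\le i\le B^2$, no marked place has its distance from $[0,n-1]$ in $(D,JD]$. Note that
$$\eps_0n\le D,\qquad JD\le n/8.$$

Let $w$ be $W$ with $2D$ letters removed from each end, and let $k=|w|=n-4D$. Form a bipartite graph as follows. Its left vertices are the words $u$ of length $3D$ such that $uw$ is a word of $K$. Its right vertices are the words $v$ of length $3D$ such that $wv$ is a word of $K$. Join $u$ to $v$ if $uwv$ is a word of $K$. Each side has at most $B$ vertices. By the choice of $D$,
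\begin{equation}\label{forced}
\begin{gathered}
\text{in $K$, the word $uw$ determines the $(J+2)D$ letters preceding $w$,}\\
\text{and $wv$ determines the $(J+2)D$ letters following $w$.}
\end{gathered}
\end{equation}

Give the edges the weights $\mu[uwv]$. Their sums at the vertices are $\mu[uw]$ and $\mu[wv]$, which are measures of words of length $n-D$. Suppose the graph is a forest. Removing leaves one at a time expresses each edge weight as an integer combination of these sums. Since $\mu[W]$ is a sum of edge weights, the proposition follows.

It remains to exclude a cycle. Suppose there are distinct $u_1,\dots,u_m$ and distinct $v_1,\dots,v_m$, where $2\le m\le B$, with $u_i$ joined to $v_i$ and to $v_{i+1}$. Shift coordinates so that $w$ occupies $[0,k-1]$. Choose $x^i,y^i\in K$ showing $u_iwv_i$ and $u_iwv_{i+1}$ respectively. Let $\Xi$ be the exchange functional of $x^1,\dots,x^m$. Every sequence obtained by exchanging pasts and futures among these points lies in $K_{n_1}$.

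\emph{The exchange is cheap.} Let $\Xi'$ be the exchange functional of $y^m,\dots,y^1$, in this reversed order. Write $P_i,F_i$ for the past and future of $x^i$. Write $P_i'$ for the past of $y^i$, and $F_i'$ for the future of $y^{i-1}$. In bilinear notation,
$$\Xi=\sum_iP_i(F_i-F_{i+1}),\qquad\Xi'=-\sum_iP'_i(F'_i-F'_{i+1}),$$
and therefore
$$\Xi+\Xi'=\sum_i(P_i-P_i')(F_i-F_{i+1})+\sum_i(P_i'-P_{i-1}')(F_i-F_i').$$
By \eqref{forced}, each term on the right is the exchange functional of two points that agree on more than $k+JD$ consecutive places. So \eqref{positive} and Lemma \ref{area} give
\begin{equation}\label{cheap}
0\le\Xi(f)\le\Xi(f)+\Xi'(f)\le Cn\,e^{-(\chi-\eps)(k+JD)}.
\end{equation}

\emph{The exchange is detectable.} Put $t=20LD$, so that $t+3D\le JD\le n/8$. Let
$$\eta=\pi\sigma^tx^1-\pi\sigma^t[x^1,x^2].$$
Since $v_1\ne v_2$, Lemma \ref{rates}(b) gives
\begin{equation}\label{eta}
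|\eta|\ge C^{-1}e^{-(\chi+\eps)(k-t+3D)}.
\end{equation}
Let $U$ be the cylinder of sequences showing $u_1w_{[0,t]}$ on $[-t-3D,0]$. Let $\ell$ be a unit linear form with $\ell(\eta)=|\eta|$, and set $\varphi=\psi_U\,\ell$.

For $j<k$, the sequences $x^i$ and $[x^i,x^{i+1}]$ agree up to time $j$. So
$$\Xi_j(\varphi)=\sum_i1_U(\sigma^jx^i)\,\ell\big(\pi\sigma^jx^i-\pi\sigma^j[x^i,x^{i+1}]\big).$$
We estimate $\Xi_j(\varphi)$ in four ranges of $j$.
\begin{itemize}
\item $|j-t|\le10D$. By Lemma \ref{LR}(a), occurrences of $w_{[0,t]}$ in $x^i$ are more than $10D$ apart. So only $j=t$ contributes, and then only $i=1$, because the $u_i$ are distinct. The contribution is $|\eta|$.
\item $j<t-10D$. By Lemma \ref{rates}(a), these terms sum to $O(e^{-(\chi-\eps)(k-t+10D)})$.
\item $t+10D<j<k$. The value $1_U(\sigma^jx^i)$ depends only on $w$, so $\Xi_j(\varphi)$ is $0$ or $\Xi_j(\ell)$. Since $\Xi=\sum_i(P_i-P_1)(F_i-F_{i+1})$, Lemma \ref{area} bounds it by $O(e^{-(\chi-\eps)k})$.
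\item $j\ge k$. Pair $x^i$ with $[x^{i-1},x^i]$. They agree on $[0,\infty)$, so their $j$th shifts give $1_U$ the same value. By Lemma \ref{rates}(a), these terms sum to $O(e^{-(\chi-\eps)k})$.
\end{itemize}
Thus $\Xi(\varphi)=|\eta|+O(ne^{-(\chi-\eps)(k-t+10D)})$. We have $\eps n\le\chi D/10$ and $t\ge20D$. By \eqref{eta}, the error term is $o(|\eta|)$, and $\Xi(\varphi)\ge e^{-\chi k}$ for large $n$. By \eqref{cutoff}, $\|\varphi\|_\H\le e^{c_1(t+3D)}\le e^{\chi JD/4}$. Hence
$$\|\Xi\|_*\ge e^{-\chi(k+JD/4)}.$$

Lemma \ref{transv} now gives $|\Xi(f)|\ge e^{-(1+\eps)\chi(k+JD/4)}$. Compare this with \eqref{cheap}, using $k+JD\le2n$:
$$\tfrac34\chi JD\le2\eps(1+\chi)n+O(\log n)\le\tfrac15\chi D+O(\log n).$$
This is false for large $n$, so the graph has no cycle.
\end{proof}

The following, with Theorem \ref{rigidLR}(a), gives Theorem \ref{structure} of Section \ref{intro}.

\begin{thm}\label{structure2} (Structural Theorem)

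\noindent Almost every $f$ has a unique maximizing measure $\mu$. If $K=\supp\mu$ is hyperbolic, then either $f$ is locked, or $K$ is a frequency-rigid subshift of a horseshoe and contains a strong connection.
\end{thm}
\begin{proof}
Take $f$ satisfying Lemmas \ref{growth}--\ref{transv} for both $T$ and $T^{-1}$. If $K$ is finite, it is a hyperbolic periodic orbit, and $f$ is locked by Lemma \ref{locking}. Otherwise $K$ is frequency-rigid by Proposition \ref{isrigid}, and linearly recurrent by Theorem \ref{rigidLR}.

Suppose $K$ contains no strong connection. By Proposition \ref{forest} and induction on length, all the numbers $\mu[W]$ lie in the group generated by finitely many of them. These generators are rational, so every $\mu[W]$ is a positive multiple of $1/q$, for one integer $q$. Then $p(n)\le q$ for all $n$. This contradicts the assumption that $K$ is infinite.
\end{proof}

\section{Series of bounded block rank}\label{series}

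We use Schmidt's subspace theorem in the following form (see \cite[\S7.2]{BoG06}). Let $F$ be a number field with ring of integers $\mathcal O_F$. For each embedding $\tau:F\to\C$, let $L_{\tau,1},\dots,L_{\tau,n}$ be independent linear forms on $F^n$, chosen equal for complex conjugate embeddings. Write $\|x\|=\max_{\tau,i}|\tau x_i|$. Then for each $\eps>0$, the non-zero $x\in\mathcal O_F^n$ satisfying
$$\prod_\tau\prod_i|\tau L_{\tau,i}(x)|\le\|x\|^{-\eps}$$
lie in finitely many proper subspaces of $F^n$.

\begin{proof}[Proof of Theorem \ref{arith}]
The $d_j$ take finitely many values, so after scaling they lie in $\mathcal O_F$. Call $\tau$ \emph{contracting} if $|\tau\lambda|<1$, and for such $\tau$ put $W_\tau=\sum_j\tau(d_j\lambda^j)$. Suppose $W_{\tau_0}=0$.

Let $q$ range over an infinite set $\mathcal Q$ as in the definition of bounded block rank. Label the blocks of length $q$ by $1,\dots,s$, and let $\omega^q_i$ be the label of the $i$th block. Put $z=\lambda^q$. Let $b_a=b_a(q)\in\mathcal O_F$ be the value at $\lambda$ of the polynomial whose coefficients form block $a$, with $b_a=0$ for unused labels. Then $|\tau b_a|=O(e^{Cq})$ for all $\tau$. For contracting $\tau$ we have $|\tau b_a|=O(1)$ and $W_\tau=\sum_i\tau(b_{\omega^q_i}z^i)$.

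Shrinking $\mathcal Q$, we may assume that $\omega^q$ converges coordinatewise to a sequence $\omega$. Put $U_a(X)=\sum_{i:\,\omega_i=a}X^i$. A superscript $<n$ will denote the terms of a series of degree less than $n$. For each fixed $n$ and contracting $\tau$, as $q\to\infty$ in $\mathcal Q$,
\begin{equation}\label{expansion}
W_\tau=\sum_a\tau\big(b_aU_a^{<n}(z)\big)+O(|\tau z|^n).
\end{equation}

\emph{Removing relations.} A \emph{relation} is a vector $(P_a)\in F[X]^s$ such that $\sum_aP_a(z)b_a=0$ for all large $q\in\mathcal Q$. Shrink $\mathcal Q$ so that the span of the relations in $F(X)^s$ has the largest possible dimension. The numbers $z$ are distinct for distinct $q$, so they eventually avoid the zeros of any given non-zero polynomial.

After relabelling, there are $0\le\rho\le s$ and $R_{ai}\in F(X)$ such that $b_a=\sum_{i\le\rho}R_{ai}(z)b_i$ for large $q$. By maximality,
\begin{equation}\label{norelation}
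\text{no non-zero $(P_i)\in F[X]^\rho$ has $\textstyle\sum_{i\le\rho}P_i(z)b_i=0$ for infinitely many $q\in\mathcal Q$.}
\end{equation}
Define Laurent series $\Phi_i=\sum_aU_aR_{ai}\in F((X))$. Apply \eqref{expansion} with $n$ increased by the orders of the poles of the $R_{ai}$ at $0$. For each fixed $n$ and contracting $\tau$, we get
\begin{equation}\label{reduced}
W_\tau=\sum_{i\le\rho}\tau\big(b_i\Phi_i^{<n}(z)\big)+O(|\tau z|^n).
\end{equation}
If all the $\Phi_i$ vanish, which includes the case $\rho=0$, then letting $q\to\infty$ gives $W_\tau=0$ for every contracting $\tau$. This is the required conclusion.

\emph{Applying the subspace theorem.} Suppose instead that some $\Phi_i$ is non-zero. After relabelling, write $\Phi_i=X^{e}\sum_{k\ge0}h_{ik}X^k$, with a common exponent $e$ and $h_{10}\ne0$. Since $W_{\tau_0}=0$, equation \eqref{reduced} gives, for each fixed $n$,
\begin{equation}\label{small}
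\Big|\tau_0\sum_{i\le\rho}\sum_{k<n}h_{ik}b_iz^k\Big|=O(|\tau_0z|^n).
\end{equation}

Fix a large integer $n$. Consider the vector $x=(b_iz^k)_{i\le\rho,\ 0\le k<2n}$, which is non-zero for large $q$ by \eqref{norelation}. Consider also the linear forms
$$L_j=\sum_{i\le\rho}\ \sum_{k<2n-j}h_{ik}X_{i,k+j},\qquad0\le j<n.$$
By \eqref{small}, $|\tau_0L_j(x)|=O(|\tau_0z|^{2n})=O(|\tau_0z|^{j+n})$.

At $\tau_0$ and its complex conjugate, take the coordinate forms with $X_{1,j}$ replaced by $L_j$ for $0\le j<n$. These forms are independent, because the substitution is triangular and $h_{10}\ne0$. At all other embeddings take the coordinate forms.

The form in position $(i,k)$ then has absolute value $O(e^{Cq}|\tau z|^k)$ at $\tau$. Each of the $n$ replaced forms gains a further factor $|\tau_0z|^n$. Since $\lambda$ is a unit, $\prod_\tau|\tau z|=1$. So the product of all the forms, over all embeddings, is
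$$O\big(e^{2n\rho[F:\Q]Cq}\,|\tau_0\lambda|^{n^2q}\big).$$
The exponent of the gain is quadratic in $n$, while that of the loss is linear. So if $n$ is large enough, the product is at most $e^{-q}$ for all large $q$.

As $\|x\|\le e^{C'nq}$, the subspace theorem applies. Infinitely many of the vectors $x$ lie in one proper subspace. The equation of a hyperplane containing it contradicts \eqref{norelation}.
\end{proof}

\begin{rem}\label{transc}
It follows that each $W_\tau$ either lies in $\tau(F)$ or is transcendental. Indeed, if it is algebraic, adjoin it to $F$, subtract it from $d_0$, and apply Theorem \ref{arith} to all extensions of $\tau$. This dichotomy is known for automatic sequences in any algebraic base \cite{AF17}, and for sequences of linear complexity in Pisot or Salem bases \cite{AB07}. Neither result suffices here, since our sequences need not be automatic and our eigenvalues are unrestricted.
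\end{rem}

\section{Typical periodic optimization for toral automorphisms}\label{toral}

Let $T$ be the automorphism of $\T^d$ induced by an irreducible hyperbolic matrix $A\in\mathrm{GL}_d(\Z)$.

\begin{prop}\label{noconnection}
A frequency-rigid subshift $K$ of a horseshoe for $T$ contains no strong connection.
\end{prop}
\begin{proof}
Let $x\ne y$ in $K$ be forward asymptotic. Since $K$ is totally disconnected, it has a continuous lift $\iota:K\to\R^d$. The function $c=A\iota-\iota\circ T$ is continuous with values in $\Z^d$. So it depends on finitely many coordinates of the coding. Put
$$v_j=\iota(T^jx)-\iota(T^jy),\qquad e_j=c(T^jx)-c(T^jy).$$
Then $v_{j+1}=Av_j-e_j$. The sequence $(v_j)_{j\in\Z}$ is bounded, and $v_j\to0$ as $j\to+\infty$. Replacing $x,y$ by iterates, we may assume that $e_j=0$ for $j\ge0$. So $v_0$ is a non-zero vector in the stable space of $A$.

Let $\lambda$ be an eigenvalue of largest modulus inside the unit disc, so that $|\lambda|=e^{-\chi^-}$. It is a unit of $F=\Q(\lambda)$. Let $\ell\in F^d$ be a non-zero row vector with $\ell A=\lambda\ell$. By irreducibility, the eigenvalues of $A$ are simple and are the conjugates of $\lambda$. So the forms $\tau(\ell)$ with $|\tau\lambda|<1$ are coordinates on the stable space.

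Iterating the recursion gives $v_0=A^nv_{-n}-\sum_{j<n}A^je_{-j-1}$. For each such $\tau$, letting $n\to\infty$ yields
$$\tau(\ell)\,v_0=-\sum_{j\ge0}\tau(d_j\lambda^j),\qquad\text{where }d_j=\ell\,e_{-j-1}\in F.$$
For large $q$, the block $(d_{iq},\dots,d_{iq+q-1})$ is determined by the codings of $x$ and $y$ on $[-(i+2)q,-(i-1)q)$. By Theorem \ref{rigidLR}(b), the sequence $(d_j)$ therefore has bounded block rank.

If $\ell v_0=0$, then Theorem \ref{arith} shows that all stable coordinates of $v_0$ vanish, which is false. So $\ell v_0\ne0$, and $d(T^nx,T^ny)\ge C^{-1}|\lambda|^n$ for large $n$. This excludes the first inequality in \eqref{strong}. The same argument for $A^{-1}$ excludes the second.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Every compact invariant set of $T$ is hyperbolic. By Theorem \ref{structure2} and Proposition \ref{noconnection}, almost every $f$ is locked. So for finite $r$, the open set $P\cap C^r(\T^d)$ is prevalent, and hence dense.

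For $r=\infty$ we must construct a suitable measure on $C^\infty(\T^d)$. For $j\ge3$, let $G_j$ be the random function of Section \ref{typical} with $r=j$, conditioned on the event $\|G_j\|_{C^j}<2^{-j}$. This event has positive probability. So for each $f_0\in C^2$ we still have $f_0+G_j\in P$ almost surely.

Let $\mathcal K_j$ be the closure in $C^2$ of the $C^3$-ball of radius $j$. It is compact, and $P$ is $C^1$-open. So there is $\delta>0$ such that, for each $f_0\in\mathcal K_j$, the $C^1$-ball of radius $\delta$ around $f_0+G_j$ lies in $P$ with probability at least $1-2^{-j}$.

Approximate $G_j$ by a random smooth function $\varphi_j$ with finitely many values, each of $C^j$ norm less than $2^{-j}$. We may arrange that $\|\varphi_j-G_j\|_{C^1}<\delta$ with probability at least $1-2^{-j}$. Then $f_0+\varphi_j\in P$ with probability at least $1-2^{1-j}$, for every $f_0\in\mathcal K_j$.

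Take the $\varphi_j$ independent. The sum $\varphi=\sum_j\varphi_j$ has a compactly supported law on $C^\infty(\T^d)$. Given a smooth $f$, for all large $j$ the function $f+\sum_{i\ne j}\varphi_i$ always lies in $\mathcal K_j$. Conditioning on it shows that $f+\varphi\in P$ with probability at least $1-2^{1-j}$. Letting $j\to\infty$, this probability is $1$. So $P\cap C^\infty(\T^d)$ is open, prevalent and dense.
\end{proof}

\end{document}
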